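\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\let\le\leqslant
\let\ge\geqslant
\let\phi\varphi
\let\setminus\smallsetminus
\def\Aut{\mathop{\rm Aut}\nolimits}
\def\Gal{\mathop{\rm Gal}\nolimits}
\def\Frob{\mathop{\rm Frob}\nolimits}
\def\et{{\rm \acute{e}t}}
\def\geom{{\rm geom}}
\def\arith{{\rm arith}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CD}{{\cal D}}
\newcommand{\CM}{{\cal M}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CP}{{\cal P}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\def\Eq{\setcounter{equation}{\value{Thm}}\addtocounter{Thm}{1}}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}

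\begin{document}

\title{Galois conjugacy of postcritically finite\\ quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Pink, the profinite iterated monodromy group of a quadratic polynomial is determined by the combinatorial type of its postcritical orbit. A well-known conjecture predicts much more: all polynomials $x^2+c$ over $\bar\BQ$ of one finite type should be Galois conjugate. We prove this for every period, provided that the postcritical orbit contains at least three non-periodic points. Equivalently, the quadratic Misiurewicz polynomials of preperiod at least four are all irreducible over~$\BQ$. For preperiod three we prove irreducibility for all but finitely many periods, and for preperiod two we bound the number of irreducible factors by an absolute constant. The case of a periodic critical point remains open.

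The proof combines the $2$-adic geometry of the curve of periodic cycles with a lattice point count.
\end{abstract}

\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}
\label{Intro}

Let $k$ be a field of characteristic different from~$2$. Every quadratic polynomial over $k$ is conjugate to $f_c(x):=x^2+c$ for a unique $c\in k$. Let $p_i:=f_c^i(0)$ be the $i^{\rm th}$ point in the orbit of the critical point~$0$. If this orbit is finite, there are unique integers $r>s\ge0$ such that $p_1,\ldots,p_r$ are distinct and $p_{r+1}=p_{s+1}$. We set $n:=r-s$ and say that $c$ has \emph{type} $(s,n)$. Thus the postcritical orbit consists of a tail of $s$ points followed by a cycle of $n$ points. The critical point is periodic if $s=0$, and otherwise it has preperiod $s+1$.

The iterates of $f_c$ form a tower of coverings of the projective line, whose monodromy is an action of an \'etale fundamental group on a rooted binary tree. Pink \cite{Pink} proved by group theory that the image $G^\geom$ of the geometric fundamental group depends, up to conjugacy, only on the type. This is remarkable, because there are about $2^{r-1}$ complex parameters of each type, and the recursions for their discrete iterated monodromy groups differ from one another \cite{BN}. It raises the question of how much of the arithmetic of the tower is determined by the type.

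The strongest conceivable answer is that everything is, because any two parameters of the same type are conjugate under $\Gal(\bar\BQ/\BQ)$. For $s\ge1$ this means that the \emph{Misiurewicz polynomial}
$$M_{s,n}(c)\ :=\ \prod_{\gamma\in\bar\BQ\ {\rm of\ type}\ (s,n)}(c-\gamma)\ \in\ \BZ[c]$$
is irreducible over~$\BQ$. This is a long-standing conjecture, see Milnor \cite{Milnor} and Benedetto-Goksel \cite{BG}. It is the dynamical counterpart of the irreducibility of cyclotomic polynomials and of Hilbert class polynomials. Our main result is:

\begin{Thm}\label{0Main}
\begin{enumerate}
\item[(a)] For all $s\ge3$ and all $n\ge1$ the polynomial $M_{s,n}$ is irreducible over~$\BQ$.
\item[(b)] For all $n\ge60$ the polynomial $M_{2,n}$ is irreducible over~$\BQ$.
\item[(c)] For all $n\ge1300$ the polynomial $M_{1,n}$ has at most $8$ irreducible factors over~$\BQ$.
\end{enumerate}
\end{Thm}

All three parts follow from one lower bound for the degree of a parameter, Theorem \ref{33Degree}. We draw the following consequences.

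\begin{enumerate}
\item[$\bullet$] In the cases (a) and (b) the type determines the whole monodromy representation of the arithmetic fundamental group, together with its inertia groups and its specializations at rational base points: see Theorem \ref{41Tower}.

\item[$\bullet$] In the same cases, all quadratic polynomials of type $(s,n)$ over finite fields are reductions of a single polynomial over a single number field. On average over $p$, exactly one element of $\BF_p$ has this type: see Theorem \ref{43Finite}.

\item[$\bullet$] If $c$ has type $(s,n)$ with $s\ge1$ and degree $D$ over~$\BQ$, then $r\le\log_2D+O(1)$ with an absolute constant. This is optimal: see Theorem \ref{42Size}.
\end{enumerate}

The idea of the proof is as follows. A parameter $\gamma$ of type $(s,n)$ comes with a cycle of length~$n$, and so defines a point on the curve $Z$ which classifies such cycles. This curve is irreducible. But over the $2$-adic region $|c|<4$ it falls apart into sheets, each parametrized by a disc of radius~$2$. The Frobenius automorphism acts on a cycle in the same way as $f_c$ does, so these parametrizations are defined over~$\BQ_2$. Together with the Eisenstein criterion this shows that one disc contains about $n2^s$ conjugates of our point, all in the closed unit disc.

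A function on $Z$ with rational coefficients which vanishes at the point must vanish at all these conjugates. By the Schwarz lemma, each order of vanishing therefore makes the leading coefficient divisible by about $n2^s$ further factors of~$2$. We show that the cost at all other places together is less than $1.76\,n+O(\log n)$ factors of~$2$. If $\gamma$ had small degree, there would be too few possible Taylor expansions to distinguish the functions on~$Z$. It is essential to use cycles instead of periodic points: this supplies the factor $n$ in the gain, and so makes the result uniform in the period.

\medskip
We now describe the relation with earlier work. Galois invariants of postcritically finite polynomials, including their monodromy groups, were studied by Pilgrim \cite{Pilgrim}. Pink's results were extended to unicritical polynomials by Adams-Hyde \cite{AH}. For basic properties of Misiurewicz polynomials, usually indexed by the preperiod $m=s+1$, see Hutz-Towsley \cite{HT}.

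Irreducibility for $n\le3$ is due to Goksel \cite{Goksel1}, \cite{Goksel2} and Buff-Epstein-Koch \cite{BEK}. Their method is the Eisenstein criterion at~$2$. In general it bounds the number of factors of $M_{s,n}$ by the number of factors modulo~$2$ of the Gleason polynomial of period~$n$, which grows like $2^{n-1}/n$. Subsections \ref{22Eisenstein} and \ref{23Small} are a version of this known argument; for the factorization modulo~$2$ see also Buff-Floyd-Koch-Parry \cite{BFKP}. To our knowledge, irreducibility for infinitely many preperiods was not known for any period $n\ge4$.

The irreducibility of the curve of periodic points is a theorem of Bousch \cite{Bousch}. Our counting argument is of the kind introduced by Perelli-Zannier \cite{PZ}, and the inequality it yields is akin to the arithmetic holonomy bounds of Calegari-Dimitrov-Tang \cite{CDT} and to the arithmetic Lefschetz theorems of Bost \cite{Bost}. Congruences at one prime have been played against complex capacities by Dimitrov \cite{Dimitrov} and, in dynamics, by Habegger-Schmidt \cite{HS}. What is new here is the application of such a bound to the $2$-adic sheets of the curve of cycles.

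\medskip
We do not prove the full conjecture. Irreducibility is left open for $s=2$ and $4\le n\le59$, and for $s=1$ and $n\ge4$. Lowering the constant $1.76$ would improve both (b) and (c). For $s=0$, that is, for the Gleason polynomials, the gain at $2$ is too small and our method gives nothing. It is also natural to ask for the analogue for $x^d+c$ with $d$ a prime power, and for the Galois group of~$M_{s,n}$.

\numberwithin{Thm}{subsection}
\renewcommand{\theequation}{\arabic{section}.\arabic{subsection}.\arabic{equation}}

\section{Generalities}
\label{1Generalities}

Throughout the article we fix integers $s,n\ge1$ and set $r:=s+n$.

\subsection{Basics}
\label{11Basics}

We view $p_i=f_c^i(0)$ as an element of $\BZ[c]$. For $i\ge1$ it is monic of degree $2^{i-1}$.

\begin{Lem}\label{11Type}
An element $\gamma$ of a field of characteristic $\not=2$ has type $(s,n)$ if and only if $p_s(\gamma)\not=0$ and $-p_s(\gamma)$ has exact period $n$ under~$f_\gamma$. In that case $p_r(\gamma)=-p_s(\gamma)$.
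\end{Lem}

\begin{Proof}
We drop $\gamma$ from the notation. If the type is $(s,n)$, then $p_r$ and $p_s$ are distinct and have the same image. Thus $p_r=-p_s\not=0$, and this point has exact period~$n$. Conversely, suppose that $-p_s$ is non-zero and has exact period~$n$. Then its image $p_{s+1}$ has exact period~$n$. Since $f_\gamma$ is injective on periodic points, $p_s$ is not periodic, and so none of $p_1,\ldots,p_s$ is. Therefore $p_1,\ldots,p_r$ are distinct and $p_{r+1}=p_{s+1}$.
\end{Proof}

In characteristic zero the parameters of type $(s,n)$ are thus roots of the monic polynomial $p_r+p_s$. They form a finite Galois invariant set of algebraic integers, so $M_{s,n}$ indeed lies in $\BZ[c]$.

\subsection{Cycles}
\label{12Cycles}

Let $\mu$ denote the M\"obius function. The \emph{dynatomic polynomial}
$$\Phi_n(c,x)\ :=\ \prod_{m|n}\bigl(f_c^m(x)-x\bigr)^{\mu(n/m)}$$
lies in $\BZ[c,x]$, and we have $f_c^n(x)-x=\prod_{m|n}\Phi_m(c,x)$: see \cite[\S4.1]{Silverman}. Hence any point of exact period $n$ is a root of~$\Phi_n$, and the converse holds whenever $f_c^n(x)-x$ is separable. The polynomial $\Phi_n$ is monic in $x$ of degree
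$$\nu\ :=\ \sum_{m|n}\mu(n/m)\,2^m,$$
which is also the number of elements of $\BF_{2^n}$ of degree $n$ over~$\BF_2$. We will use the following result, for which see \cite{Bousch} or \cite{BT}.

\begin{Thm}[Bousch]\label{12Bousch}
The polynomial $\Phi_n$ is irreducible in $\BC[c,x]$.
\end{Thm}

Thus $R:=\BZ[c,x]/(\Phi_n)$ is an integral domain which is free of rank $\nu$ over $\BZ[c]$. The substitution $x\mapsto f_c(x)$ defines a $\BZ[c]$-automorphism $\sigma$ of $R$ of order~$n$. Its invariants $R^\sigma$ are functions on the curve of cycles.

\begin{Lem}\label{12Basis}
There exist $\nu/n$ elements of $R^\sigma$ which are linearly independent over $\BZ[c]$.
\end{Lem}

\begin{Proof}
The ring $R\otimes_{\BZ[c]}\BQ(c)$ is a field of degree $\nu$ over $\BQ(c)$, so the fixed field of $\sigma$ has degree $\nu/n$. Take a basis and clear denominators.
\end{Proof}

We fix such elements $\tau_1,\ldots,\tau_{\nu/n}$, together with representatives in $\BZ[c,x]$.

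\subsection{Complex estimates}
\label{13Complex}

Let $\CM\subset\BC$ be the Mandelbrot set. It contains all complex parameters of type $(s,n)$, and on it we have $|p_i|\le2$ for all~$i$. By Douady-Hubbard \cite{DH} there is a conformal isomorphism $\Theta\colon\BC\setminus\CM\to\{|z|>1\}$ with $\Theta(c)/c\to1$ for $c\to\infty$.

For any integer $i\ge0$ with binary expansion $i=\sum_{m\in I}2^m$ we set
$$q_i\ :=\ \prod_{m\in I}p_{m+1}\ \in\ \BZ[c].$$
This polynomial is monic of degree~$i$.

\begin{Lem}\label{13Growth}
If $c\in\BC$ has distance at most $1/n^2$ from~$\CM$, then $|q_i(c)|\le(i+1)\exp(i/n)$.
\end{Lem}

\begin{Proof}
On $\CM$ we have $|q_i|\le2^{|I|}\le i+1$. So assume that $c\not\in\CM$ and write $|\Theta(c)|=\exp(g)$. The maximum principle for $q_i/\Theta^i$ yields $|q_i(c)|\le(i+1)\exp(ig)$. For any $c_0\in\CM$ the function $F(z):=1/(\Theta^{-1}(1/z)-c_0)=z+O(z^2)$ is univalent on the unit disc. By Koebe's growth theorem \cite[Thm.~2.6]{Duren} it satisfies $|F(z)|\le|z|/(1-|z|)^2$. For $z=1/\Theta(c)$ this means that $|c-c_0|\ge4\sinh^2(g/2)\ge g^2$. Therefore $g\le1/n$.
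\end{Proof}

For $\gamma\in\BC$ we set $\Lambda(\gamma):=1+\sqrt{1+4|\gamma|}$. If $|2x|>\Lambda(\gamma)$, then $|f_\gamma(x)|\ge|x|^2-|\gamma|>|x|$. Hence
\Eq
\begin{equation}\label{13Periodic}
|2x|\ \le\ \Lambda(\gamma)\qquad\hbox{for every periodic point $x$ of $f_\gamma$.}
\end{equation}

\begin{Lem}\label{13Average}
Assume that $n\ge2$, and let $\gamma\in\bar\BQ$ have type $(s,n)$. Then $\Lambda(\gamma')\ge1+\sqrt2$ for all complex conjugates $\gamma'$ of~$\gamma$, and the average of $\log_2\Lambda(\gamma')$ over them is less than $1.76$.
\end{Lem}

\begin{Proof}
If $|\gamma'|<1/4$, then $f_{\gamma'}$ maps the disc $|x|<1/2$ into itself and strictly decreases distances there. So any periodic point in the orbit of $0$ is fixed, contrary to $n\ge2$. Thus $1/4\le|\gamma'|\le2$, which implies the first assertion.

As $\sum_{m|n}\mu(n/m)=0$, we have $\Phi_n(0,x)=\prod_{m|n}(x^{2^m-1}-1)^{\mu(n/m)}$ and hence $\Phi_n(0,0)=1$. By Lemma \ref{11Type} the algebraic integer $\gamma$ is a root of $\Phi_n(c,-p_s(c))$, which has constant term~$1$. Therefore $\gamma$ is a unit, and the numbers $y:=\log_2|\gamma'|\in[-2,1]$ have average~$0$. The function $y\mapsto\log_2(1+\sqrt{1+4\cdot2^y})$ is convex, because sums and square roots preserve logarithmic convexity. Bounding it by its chord over $[-2,1]$, we find that its average is at most $\frac23\cdot2+\frac13\log_2(1+\sqrt2)=1.757\ldots$
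\end{Proof}

\section{The prime $2$}
\label{2Two}

In this section we work in $\bar\BQ_2$, with the absolute value normalized by $|2|=1/2$. Let $\CO$ be the ring of integers in the unramified extension of $\BQ_2$ of degree~$n$, and let $\Frob$ be its Frobenius automorphism. We introduce a new variable $\beta$ and substitute $c=\beta-\beta^2$. Then
\Eq
\begin{equation*}
f_c(\beta+y)\ =\ \beta+y^2+2\beta y.
\end{equation*}

\subsection{Periodic points}
\label{21Periodic}

\begin{Prop}\label{21Sheets}
There exist power series $x_\eta\in\CO[[\beta]]$ for all $\eta\in\BF_{2^n}$ such that:
\begin{enumerate}
\item[(a)] The difference $x_\eta-\beta$ lies in $\CO[[2\beta]]$, and its constant term has residue class~$\eta$. In particular $x_\eta$ converges for $|\beta|<2$ and is congruent to $\beta+\eta$ modulo~$2$.
\item[(b)] We have $f_c(x_\eta)=x_{\eta^2}=\Frob(x_\eta)$, where $\Frob$ acts on the coefficients.
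\item[(c)] For any $b\in\bar\BQ_2$ with $|b|\le1$, the values $x_\eta(b)$ are distinct and are all the fixed points of $f^n_{b-b^2}$. The exact period of $x_\eta(b)$ is the degree of $\eta$ over~$\BF_2$.
\end{enumerate}
\end{Prop}

\begin{Proof}
Consider the polynomial $g(y):=y^2+zy$ over the complete local ring $\CO[[z]]$. Modulo the maximal ideal, $g^n(y)-y$ becomes the split separable polynomial $y^{2^n}-y$. By Hensel's lemma it therefore has a unique root $y_\eta\in\CO[[z]]$ in each residue class~$\eta$. Both $g(y_\eta)$ and $\Frob(y_\eta)$ are roots in the class~$\eta^2$, so both are equal to $y_{\eta^2}$. Thus $x_\eta:=\beta+y_\eta(2\beta)$ satisfies (a) and (b). The $2^n$ values $x_\eta(b)$ have distinct residue classes by (a), and so (c) follows from (b).
\end{Proof}

\subsection{Eisenstein polynomials}
\label{22Eisenstein}

We set
\Eq
\begin{equation}\label{22NDef}
N\ :=\ \biggl\{\begin{array}{ll}
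2^s & \hbox{if $n\nmid s$,}\\[3pt]
2^s-1 & \hbox{if $n\mid s$.}
\end{array}
\end{equation}

\begin{Prop}\label{22Degree}
There are precisely $\nu N$ elements $b\in\bar\BQ_2$ such that $b-b^2$ has type $(s,n)$. Each of them satisfies $|b|\le1$, has degree $nN$ over~$\BQ_2$, and has a residue class of degree $n$ over~$\BF_2$.
\end{Prop}

\begin{Proof}
Any such $b$ is integral, because $b-b^2$ is. We calculate in the ring $\CO\langle\beta\rangle$ of power series whose coefficients tend to zero. By the Weierstrass preparation theorem, an element of this ring whose reduction modulo $2$ is a monic polynomial is a unit times a monic polynomial with the same reduction. In particular $x_\eta$ is a unit times $\beta-b_\eta$ for some $b_\eta\in\CO$ with residue class~$\eta$.

For any $\eta$ of degree $n$ set $h_\eta:=p_s+f_c^s(x_\eta)$. By Lemma \ref{11Type} and Proposition \ref{21Sheets}, the elements $b$ in question are the zeros of these $h_\eta$ in the closed unit disc at which $p_s$ does not vanish. Induction shows that $p_i\equiv\beta+\beta^{2^i}$ modulo~$2$ for all $i\ge1$. Since $f_c^s(x_\eta)\equiv\beta+\eta^{2^s}$, it follows that
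$$h_\eta\ \equiv\ (\beta+\eta)^{2^s}\pmod 2.$$

Suppose first that $n\nmid s$, and set $h^*_\eta:=h_\eta$. At a common zero of $h_\eta$ and $p_s$, the point $0$ would have exact period $n$ and be fixed by~$f_c^s$, which is impossible. At $\beta=b_\eta$ we have $x_\eta=0$ and hence $h_\eta^*=2p_s$. Here $p_s$ is a unit, because its residue class $\eta+\eta^{2^s}$ is non-zero.

Suppose now that $n\mid s$, so that $f_c^s(x_\eta)=x_\eta$. Write $f_c^s(x)=p_s+x^2H(c,x)$ with $H\in\BZ[c,x]$. Then $h_\eta=p_s+x_\eta=x_\eta h^*_\eta$ with $h^*_\eta:=2-x_\eta H(c,x_\eta)$. Thus $h^*_\eta(b_\eta)=2$, and the zeros of $h_\eta$ at which $p_s$ does not vanish are the zeros of~$h^*_\eta$.

In both cases we have $h^*_\eta\equiv(\beta-b_\eta)^N$ modulo $2$ and $|h^*_\eta(b_\eta)|=1/2$. So $h^*_\eta$ is a unit times an Eisenstein polynomial of degree $N$ in $\beta-b_\eta$. It therefore has $N$ distinct zeros in the closed unit disc, all with residue class~$\eta$. Summing over $\eta$ gives the number $\nu N$. For each zero $b$ the field $\BQ_2(b)$ has residue degree at least~$n$, so it contains~$\CO$. Its degree is therefore~$nN$.
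\end{Proof}

For any integral $\gamma$ the equation $b-b^2=\gamma$ has two distinct solutions $b$ and $1-b$, because its discriminant $1-4\gamma$ is a unit. Thus we obtain:

\begin{Cor}\label{22Total}
The degree of $M_{s,n}$ is $\nu N/2$.
\end{Cor}

\subsection{Small cases}
\label{23Small}

The following known result \cite{Goksel1}, \cite{Goksel2}, \cite{BEK} is now immediate.

\begin{Prop}\label{23SmallProp}
If $n\le3$, then $M_{s,n}$ is irreducible over $\BQ_2$ and hence over~$\BQ$.
\end{Prop}

\begin{Proof}
For $n=1,2,3$ the degree of $M_{s,n}$ is $N$, $N$, $3N$, respectively. By Proposition \ref{22Degree} any root $b-b^2$ has degree at least $nN/2$ over~$\BQ_2$, which settles the case $n=2$. If $n$ is odd, the residue classes of $b$ and $1-b$ have different traces to~$\BF_2$. Then no two of the $nN$ conjugates of $b$ have sum~$1$, and so $b-b^2$ has degree~$nN$.
\end{Proof}

\section{Irreducibility}
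\label{3Irreducibility}

Throughout this section we assume that $n\ge4$. We fix a parameter $\gamma\in\bar\BQ$ of type $(s,n)$ and set $K:=\BQ(\gamma)$ and $D:=[K:\BQ]$. The points $\xi_i:=f_\gamma^i(-p_s(\gamma))\in\CO_K$, indexed by $i\in\BZ/n\BZ$, form a cycle of length~$n$. We set
$$\delta\ :=\ 1-\prod_{i\in\BZ/n\BZ}2\xi_i.$$
This element is congruent to $1$ modulo~$2$, so it is non-zero and a unit at all places above~$2$.

\subsection{Taylor coefficients}
\label{31Taylor}

The derivative of $f_\gamma^n(x)-x$ at $\xi_0$ is $-\delta$. Hence there is a unique $X(t)\in K[[t]]$ with $X(0)=\xi_0$ and $f^n_{\gamma+t}(X(t))=X(t)$. It has exact period $n$ and is therefore a root of $\Phi_n(\gamma+t,x)$. For any $P\in R$ we define elements $\alpha_j(P)\in K$ by
\Eq
\begin{equation}\label{31AlphaDef}
P\bigl(\gamma+t,X(t)\bigr)\ =\ \sum_{j\ge0}\alpha_j(P)\cdot(t/\delta)^j.
\end{equation}

\begin{Lem}\label{31Injective}
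Any $P\in R$ is determined by the sequence $\alpha_0(P),\alpha_1(P),\ldots$
\end{Lem}

\begin{Proof}
The homomorphism $R\to K[[t]]$ given by (\ref{31AlphaDef}) is injective on $\BZ[c]$. By Theorem \ref{12Bousch} the ring $R$ is an integral domain, and it is finite over $\BZ[c]$. So every non-zero ideal of $R$ meets $\BZ[c]$ non-trivially, and the kernel is zero.
\end{Proof}

We will estimate the first non-zero coefficient in (\ref{31AlphaDef}) by Cauchy's inequality. For this we need large analytic discs on the curve. They need not be graphs over the $c$-line.

\begin{Prop}\label{31Disc}
Embed $K$ into $\BC$, or into $\BC_p$ for some prime~$p$. In the first case set
$$U\ :=\ \frac{1}{2n^2(\Lambda(\gamma)^n+1)}\qquad\hbox{and}\qquad\varepsilon\ :=\ \frac1{n^2},$$
and in the second case set $U:=\varepsilon:=1$. Then there exist analytic functions $c(u)$ and $x(u)$ on the disc $|u|<U$ such that:
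\begin{enumerate}
\item[(a)] We have $c(u)=\gamma+\delta u+O(u^2)$ and $x(0)=\xi_0$ and $f^n_{c(u)}(x(u))=x(u)$.
\item[(b)] We have $|c(u)-\gamma|\le\varepsilon$ and $|x(u)-\xi_0|\le\varepsilon$ everywhere.
\end{enumerate}
\end{Prop}

\begin{Proof}
We move all points of the cycle at once. Consider a vector $y=(t,y_0,\ldots,y_{n-1})$. The points $\xi_i+y_i$ are cyclically permuted by $f_{\gamma+t}$ if and only if
$$y_{i+1}-2\xi_iy_i-t\ =\ y_i^2\qquad\hbox{for all $i\in\BZ/n\BZ$.}$$
We write these equations as $Jy=Q(y)$, with an $n\times(n+1)$-matrix $J$ and $Q(y):=(y_i^2)_i$. Let $J_0$ be the square matrix obtained by deleting the column of~$t$. Its determinant is $\pm\delta$. The kernel of $J$ is spanned by the vector
$$v\ :=\ (\delta,v_0,\ldots,v_{n-1})\qquad\hbox{with}\qquad v_i\ :=\ \sum_{j=0}^{n-1}\ \prod_{h=i-j}^{i-1}2\xi_h,$$
because $v_{i+1}-2\xi_iv_i=\delta$. By Cramer's rule the maximal minors of $J$ are therefore, up to sign, the entries of~$v$.

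We use the maximum norm on vectors and set $m:=\|v\|>0$. Inverting a square submatrix of $J$ whose determinant has absolute value~$m$, and inserting a row of zeros, we obtain a matrix $B$ with $JB=1$. Its non-zero entries are minors of $J$ of size $n-1$, divided by an element of absolute value~$m$. It now suffices to solve the fixed point equation
\Eq
\begin{equation}\label{31Fixed}
y\ =\ uv+BQ(y).
\end{equation}

In the $p$-adic case all entries of $J$ are integral, so $m\le1$ and $\|B\|\le1/m$. For $|u|<1$ the right hand side of (\ref{31Fixed}) maps the ball $\|y\|\le m|u|$ into itself, with Lipschitz constant at most~$|u|$.

In the complex case abbreviate $\Lambda:=\Lambda(\gamma)\ge2$. From (\ref{13Periodic}) we get $m\le\Lambda^n+1$. After deleting any row from~$J_0$, the bipartite graph of the positions $(i,i)$ and $(i,i+1)$ in the remaining rows is a path. So the expansion of a minor of $J_0$ of size $h<n$ has at most one non-zero term, and the minor has absolute value at most~$\Lambda^h$. Expanding along the column of $t$ if necessary, we find that any minor of $J$ of size $n-1$ has absolute value at most
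$$\max\bigl\{\Lambda^{n-1},\,(n-1)\Lambda^{n-2}\bigr\}\ \le\ n\Lambda^n/4.$$
Hence $\|B\|\le S/m$ with $S:=n^2\Lambda^n/4$, and we have $4SU<1$. For $|u|<U$ the right hand side of (\ref{31Fixed}) therefore maps the ball $\|y\|\le2m|u|$ into itself, with Lipschitz constant at most $4S|u|<1$. Note that $2mU\le1/n^2$.

In both cases, iteration starting from $y=0$ yields polynomials in $u$ which converge uniformly on every smaller disc. The limit is an analytic solution $y(u)=uv+O(u^2)$ of (\ref{31Fixed}) with $\|y(u)\|\le\varepsilon$. The functions $c(u):=\gamma+t(u)$ and $x(u):=\xi_0+y_0(u)$ have the desired properties.
\end{Proof}

For any embedding $\iota\colon K\to\BC$ let $U_\iota$ denote the radius in Proposition \ref{31Disc}. We abbreviate
\Eq
\begin{equation}\label{31EllDef}
\ell\ :=\ 1.76\,n+2\log_2n+1.1.
\end{equation}

\begin{Lem}\label{31Mean}
The product over all $\iota\colon K\to\BC$ satisfies $\prod_\iota U_\iota^{-1}\le2^{\ell D}$.
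\end{Lem}

\begin{Proof}
By Lemma \ref{13Average} we have $\Lambda(\iota\gamma)^n\ge(1+\sqrt2)^4>33$. Thus $U_\iota^{-1}\le2^{1.1}n^2\Lambda(\iota\gamma)^n$, and the second part of that lemma finishes the proof.
\end{Proof}

\subsection{Leading coefficients}
\label{32Leading}

Set $w:=4\exp(1/n)$. For any integer $L\ge1$ let $\CD_L\subset R^\sigma$ be the set of all elements
\Eq
\begin{equation}\label{32PDef}
P\ =\ \sum_{h=1}^{\nu/n}\ \sum_{i=0}^{L-1}\ a_{hi}\cdot4^iq_i(c)\cdot\tau_h
\qquad\hbox{with $a_{hi}\in\BZ$ and $|a_{hi}|\le w^{L-i}$.}
\end{equation}

\begin{Prop}\label{32Bounds}
There exists an integer $C\ge1$ with the following property. For any $L\ge1$ and $j\ge0$ and any $P\in\CD_L$ with $\alpha_0(P)=\ldots=\alpha_{j-1}(P)=0$ we have:
\begin{enumerate}
\item[(a)] $|\iota\alpha_j(P)|\le CL^2w^LU_\iota^{-j}$ for every embedding $\iota\colon K\to\BC$.
\item[(b)] $\alpha_j(P)\in2^{jnN-C}\CO_K$.
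\end{enumerate}
\end{Prop}

\begin{Proof}
Abbreviate $\alpha:=\alpha_j(P)$, and consider the functions from Proposition \ref{31Disc} for any embedding of~$K$. By the uniqueness of $X$ we have $x(u)=X(c(u)-\gamma)$ as formal power series. Since $(c(u)-\gamma)/\delta=u+O(u^2)$, it follows that
$$P\bigl(c(u),x(u)\bigr)\ =\ \alpha u^j+O(u^{j+1}).$$
In the complex case $c(u)$ stays within $1/n^2$ of~$\CM$, and $|c(u)|,|x(u)|\le3$. So the $\tau_h$ are bounded on the disc, and Lemma \ref{13Growth} yields $|a_{hi}4^iq_i(c(u))|\le Lw^L$. Cauchy's inequality now implies (a) for any sufficiently large~$C$. In the $p$-adic case $P(c(u),x(u))$ is bounded by $1$ on the open unit disc, so $|\alpha|\le1$. Thus $\alpha$ is an algebraic integer.

To prove (b) it remains to show that $|\alpha|\le2^{C-jnN}$ for every embedding $K\to\bar\BQ_2$. Choose $b$ with $b-b^2=\gamma$. By Proposition \ref{21Sheets} (c) we have $\xi_0=x_\eta(b)$ for some $\eta$ of degree~$n$. The series $x_\eta$ is a root of $\Phi_n(\beta-\beta^2,x)$, so we can form
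$$\phi(\beta)\ :=\ P\bigl(\beta-\beta^2,x_\eta(\beta)\bigr)\ \in\ \CO[[\beta]].$$
By Proposition \ref{21Sheets} (b), applying $\Frob$ to $\phi$ has the same effect as applying $\sigma$ to~$P$. As $P$ is $\sigma$-invariant, we deduce that $\phi\in\BZ_2[[\beta]]$.

For $1<\varrho<2$ let $\|\ \|_\varrho$ denote the Gauss norm of radius~$\varrho$. Then $\|\beta-\beta^2\|_\varrho<4$ and hence $\|4^iq_i(\beta-\beta^2)\|_\varrho\le1$. Also $\|x_\eta\|_\varrho<2$ by Proposition \ref{21Sheets} (a). Therefore $\|\phi\|_\varrho\le2^C$, provided that $C$ is at least twice the total degree of each~$\tau_h$.

Near $\beta=b$ we have $x_\eta(\beta)=X(\beta-\beta^2-\gamma)$, again by the uniqueness of~$X$. So $\phi$ vanishes to order at least $j$ at~$b$, and its $j^{\rm th}$ Taylor coefficient there is $\alpha\cdot((1-2b)/\delta)^j$. This has the same absolute value as~$\alpha$.

Let $E\in\BZ_2[\beta]$ be the minimal polynomial of~$b$, which has degree $nN$ by Proposition \ref{22Degree}. Since $\phi$ has coefficients in~$\BZ_2$, it vanishes to order at least $j$ at every root of~$E$. Thus $\phi=E^j\psi$ for a series $\psi$ which converges for $|\beta|<2$. As $\|E\|_\varrho=\varrho^{nN}$ and $|E'(b)|\le1$, we conclude that
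$$|\alpha|\ =\ |E'(b)|^j\cdot|\psi(b)|\ \le\ \|\psi\|_\varrho\ \le\ 2^C\varrho^{-jnN}.$$
Letting $\varrho$ tend to $2$ proves (b).
\end{Proof}

\subsection{Counting}
\label{33Counting}

\begin{Lem}\label{33Box}
Let $A$ be a subset of $K$ and $Y$ a positive real number. Suppose that any difference of two elements of $A$ lies in $\CO_K$ and has norm at most $Y^D$ in absolute value. Then $|A|\le(\lfloor Y\rfloor+1)^D$.
\end{Lem}

\begin{Proof}
Set $m:=\lfloor Y\rfloor+1$. Any non-zero element of $m\CO_K$ has norm at least $m^D>Y^D$ in absolute value. So a translate of $A$ injects into $\CO_K/m\CO_K$, which has $m^D$ elements.
\end{Proof}

\begin{Thm}\label{33Degree}
For any $s\ge1$ and $n\ge4$ and any $\gamma\in\bar\BQ$ of type $(s,n)$ we have
$$\frac{[\BQ(\gamma):\BQ]}{\deg M_{s,n}}\ \ge\ \frac{n-\ell/N}{n+0.73},$$
where $N$ and $\ell$ are defined by (\ref{22NDef}) and (\ref{31EllDef}).
\end{Thm}

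\begin{Proof}
We may assume that $\kappa:=nN-\ell$ is positive. Let $\CP_L\subset\CD_L$ be the set of elements (\ref{32PDef}) with all $a_{hi}\ge0$. We count it in two ways for $L\to\infty$, with all other data fixed.

The elements $q_i\tau_h$ are linearly independent over~$\BZ$, and there are at least $w^{L-i}$ choices for~$a_{hi}$. Therefore
\Eq
\begin{equation}\label{33Lower}
\log_2|\CP_L|\ \ge\ \frac{\nu}{n}\cdot\frac{L^2}{2}\cdot\log_2w.
\end{equation}

On the other hand, consider those $P\in\CP_L$ for which $\alpha_0(P),\ldots,\alpha_{j-1}(P)$ take prescribed values. The difference of any two of them lies in $\CD_L$ and satisfies the assumption of Proposition \ref{32Bounds}. By that proposition and Lemma \ref{31Mean}, the set of their values $2^{C-jnN}\alpha_j(P)$ satisfies the assumption of Lemma \ref{33Box} with
$$Y_j\ :=\ 2^CCL^2w^L\cdot2^{-j\kappa}.$$
So once the earlier coefficients are known, there are at most $(\lfloor Y_j\rfloor+1)^D$ possibilities for $\alpha_j(P)$. In particular there is at most one if $Y_j<1$. By Lemma \ref{31Injective} the coefficients determine~$P$. Since $\log_2Y_j=L\log_2w-j\kappa+O(\log L)$ uniformly in~$j$, it follows that
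\Eq
\begin{equation}\label{33Upper}
\log_2|\CP_L|\ \le\ D\sum_{j:\,Y_j\ge1}(1+\log_2Y_j)\ =\ D\cdot\frac{(L\log_2w)^2}{2\kappa}+O(L\log L).
\end{equation}

Comparing the coefficients of $L^2$ in (\ref{33Lower}) and (\ref{33Upper}) shows that $D\ge\nu\kappa/(n\log_2w)$. Now divide by $\deg M_{s,n}=\nu N/2$ and use that $\frac n2\log_2w=n+\frac{1}{2\log2}<n+0.73$.
\end{Proof}

\noindent{\bf Proof of Theorem \ref{0Main}.}\
By Proposition \ref{23SmallProp} we may assume that $n\ge4$. If $M_{s,n}$ is reducible, some irreducible factor has at most half its degree. By Theorem \ref{33Degree} this is impossible if
\Eq
\begin{equation}\label{33Criterion}
1.76\,n+2\log_2n+1.1\ <\ N\cdot\Bigl(\frac n2-0.365\Bigr).
\end{equation}

For $s=3$ we have $n\nmid s$ and hence $N=8$, while for $s\ge4$ we have $N\ge15$. So for $s\ge3$ it suffices that $2.24\,n-2\log_2n>4.02$. The left hand side is $4.96$ for $n=4$ and increases from there. This proves (a).

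For $s=2$ we have $N=4$, and (\ref{33Criterion}) means that $0.24\,n-2\log_2n>2.56$. The left hand side is $2.586\ldots$ for $n=60$ and increases from there. This proves (b).

For $s=1$ we have $N=2$, and the bound in Theorem \ref{33Degree} is $(0.12\,n-\log_2n-0.55)/(n+0.73)$. This exceeds $1/9$ if $0.08\,n>9\log_2n+5.68$, which holds for all $n\ge1300$. Then there are at most $8$ factors, proving (c).
\hfill$\square$

\section{Consequences}
\label{4Consequences}

\subsection{Iterated monodromy groups}
\label{41Monodromy}

Consider $\gamma\in\bar\BQ$ of type $(s,n)$. Set $K_\gamma:=\BQ(\gamma)$ and $P_\gamma:=\{p_1(\gamma),\ldots,p_r(\gamma),\infty\}$, and choose a base point $a\in\BQ\setminus P_\gamma$. The iterated preimages of $a$ in $\bar\BQ$ form a rooted binary tree~$T_\gamma$. As in \cite[\S1.7]{Pink} we have the monodromy representation
$$\rho_\gamma\colon\ \Pi_\gamma\ :=\ \pi_1^\et(\BP^1_{K_\gamma}\setminus P_\gamma,a)\ \longrightarrow\ \Aut(T_\gamma).$$
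Let $G^\arith_\gamma$ denote its image and $G^\geom_\gamma$ the image of the geometric fundamental group. The point $a$ defines a section $\Gal(\bar\BQ/K_\gamma)\to\Pi_\gamma$. Its image $G_{\gamma,a}$ under $\rho_\gamma$ is the Galois group of the field generated over $K_\gamma$ by all iterated preimages of~$a$.

\begin{Thm}\label{41Tower}
Assume that $s\ge3$, or that $s=2$ and $n\ge60$. Let $\gamma'\in\bar\BQ$ be any other parameter of type $(s,n)$. Then $a\not\in P_{\gamma'}$, and there exist isomorphisms $\Pi_\gamma\cong\Pi_{\gamma'}$ and $T_\gamma\cong T_{\gamma'}$ such that:
\begin{enumerate}
\item[(a)] The representation $\rho_\gamma$ corresponds to $\rho_{\gamma'}$.
\item[(b)] The geometric fundamental groups correspond to each other, and so do the sections defined by~$a$.
\item[(c)] For each $i$ the inertia and decomposition groups above $p_i(\gamma)$ correspond to those above $p_i(\gamma')$, and likewise above~$\infty$.
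\end{enumerate}
In particular, up to an isomorphism of trees the triple $(G^\geom_\gamma,G^\arith_\gamma,G_{\gamma,a})$ depends only on $(s,n)$ and~$a$.
\end{Thm}

\begin{Proof}
By Theorem \ref{0Main} some automorphism of $\bar\BQ$ sends $\gamma$ to~$\gamma'$. It fixes $a$ and~$\infty$, carries $K_\gamma$ to $K_{\gamma'}$ and $p_i(\gamma)$ to $p_i(\gamma')$, and transforms $f_\gamma$ into~$f_{\gamma'}$. It therefore induces an isomorphism of schemes between the two towers of coverings which respects all marked points. Everything follows from the functoriality of the fundamental group.
\end{Proof}

For $G^\geom_\gamma$ alone this recovers, in the stated range and in characteristic zero, the conjugacy result in \cite[Thm.~3.10.2]{Pink}.

\subsection{Size}
\label{42SizeSub}

\begin{Thm}\label{42Size}
There exists an absolute constant $C_0$ such that for all $s,n\ge1$, any $\gamma\in\bar\BQ$ of type $(s,n)$ satisfies
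$$2^{r-C_0}\ \le\ [\BQ(\gamma):\BQ]\ \le\ 2^{r-1}.$$
\end{Thm}

\begin{Proof}
We have $2^{n-1}\le\nu\le2^n$ and $2^{s-1}\le N\le2^s$. So Corollary \ref{22Total} shows that the degree of $M_{s,n}$ lies between $2^{r-3}$ and $2^{r-1}$. By the proof of Theorem \ref{0Main}, for all but finitely many types every irreducible factor has at least one ninth of this degree. The remaining types affect only the constant.
\end{Proof}

\subsection{Finite fields}
\label{43FiniteSub}

\begin{Thm}\label{43Finite}
Assume that $s\ge3$, or that $s=2$ and $n\ge60$, and fix one $\gamma\in\bar\BQ$ of type $(s,n)$.
\begin{enumerate}
\item[(a)] Any element of type $(s,n)$ in a field $k$ of characteristic $\not=2$ is the image of $\gamma$ under a ring homomorphism $\BZ[\gamma]\to k$.
\item[(b)] The average over the odd primes $p\le x$ of the number of elements of $\BF_p$ of type $(s,n)$ tends to $1$ for $x\to\infty$.
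\end{enumerate}
\end{Thm}

\begin{Proof}
The polynomial
$$F(c)\ :=\ \Phi_n(c,-p_s(c))\ =\ \prod_{m|n}(p_{s+m}+p_s)^{\mu(n/m)}\ \in\ \BZ[c]$$
is monic, so its roots in $\bar\BQ$ are integral. At any such root $f_c^n(x)-x$ is separable by Proposition \ref{21Sheets} (c), so that $-p_s$ has exact period~$n$. By Lemma \ref{11Type} every root of $F$ is thus a root of $p_sM_{s,n}$. Hence $F$ divides a power of $p_sM_{s,n}$ in $\BZ[c]$. By the same lemma, any element of $k$ of type $(s,n)$ is a root of $F$ but not of~$p_s$, and therefore a root of~$M_{s,n}$. Since $\BZ[\gamma]\cong\BZ[c]/(M_{s,n})$ by Theorem \ref{0Main}, this proves (a).

Conversely, $M_{s,n}$ divides $p_{r+1}-p_{s+1}$ and is coprime over $\BQ$ to $p_i-p_j$ for all $1\le i<j\le r$. So for almost all $p$ the elements of $\BF_p$ of type $(s,n)$ are precisely the roots of $M_{s,n}$ in~$\BF_p$. For almost all $p$ these correspond to the primes of $\BQ(\gamma)$ of norm~$p$. Thus (b) follows from the prime ideal theorem.
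\end{Proof}

\end{document}
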